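\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hdim}{Hdim}

\begin{document}

\title[Bi-Lipschitz pieces of maps into Carnot groups]{Bi-Lipschitz pieces of maps from PI spaces to Carnot groups}
\author{Claude}
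\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of Semmes: if a Lipschitz map from a subset of an Ahlfors $Q$-regular PI space into a Carnot group has an image of positive $Q$-dimensional measure, then it is bi-Lipschitz on a set of positive measure. In fact, the map splits into countably many bi-Lipschitz pieces, up to a set with null image. David and Kinneberg proved this for Euclidean targets, and reduced the general case to a property of the tangent measures of the image. We obtain that property from a new criterion for a measure on a Carnot group to have unique flat tangents.
\end{abstract}

\maketitle

\section{Introduction}

Call a Lipschitz map on a space of Hausdorff dimension $Q$ \emph{non-degenerate} if its image has positive $Q$-dimensional Hausdorff measure. The obvious way for a map to be non-degenerate is to be bi-Lipschitz on a set of positive measure. We are interested in when this is the only way.

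It is the only way if the domain is Euclidean, whatever the target \cite{Fe,Ki}, and in that case there are quantitative statements \cite{Da,Jo,Sc}. The same holds for maps between Carnot groups \cite{Me,Li}. Beyond rectifiable domains, however, the target must be restricted. Le Donne, Li, and Rajala \cite{LLR} found a non-degenerate map from the Heisenberg group to an Ahlfors regular space with no bi-Lipschitz pieces. Li and Schul \cite{LS} showed that, among spaces of positive lower density, the existence of bi-Lipschitz pieces for all non-degenerate maps from subsets into all targets characterizes rectifiability.

The domains in this paper are PI spaces, that is, complete doubling metric measure spaces that support a Poincar\'e inequality. The targets are Carnot groups with their Carnot--Carath\'eodory metrics.

\subsection{Semmes' conjecture and the main results}
Semmes proposed the following.

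\begin{conj}[\cite{Se}, Conjecture 5.3]\label{conj}
Suppose that $f$ is a Lipschitz map from a subset $A$ of an Ahlfors $Q$-regular PI space into a Carnot group, and that $\HH^Q(f(A))>0$. Then $f$ is bi-Lipschitz on some subset of $A$ of positive $\HH^Q$-measure.
\end{conj}

David and Kinneberg \cite{DK} showed that such a map has bi-Lipschitz tangents. They proved the conjecture when the target is Euclidean or has Hausdorff dimension exactly $Q$. For other targets, they showed that a bi-Lipschitz decomposition exists if and only if the tangent measures of the image almost everywhere have connected support. To our knowledge, the general case has remained open. We prove it here.

\begin{theorem}\label{piecethm}
Let $X$ be an Ahlfors $Q$-regular PI space, $A\subset X$ any subset, $\G$ any Carnot group, and $f\colon A\to\G$ a Lipschitz map. There are countably many relatively closed sets $A_i\subset A$ such that each $f|_{A_i}$ is bi-Lipschitz and
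$$\HH^Q\Big(f\Big(A\setminus\bigcup_i A_i\Big)\Big)=0.$$
In particular, Conjecture \ref{conj} is true.
\end{theorem}

The theorem is qualitative: we do not bound the size of the pieces or their bi-Lipschitz constants. It rests on a description of the image. For a measure $m$ on $\G$, write
$$m_{y,r}=r^{-Q}(T_{y,r})_\# m,\qquad\text{where } T_{y,r}(z)=\delta_{1/r}(y^{-1}z).$$

\begin{theorem}\label{imagethm}
In the setting of Theorem \ref{piecethm}, let $A$ be compact and put $\nu=\HH^Q|_{f(A)}$. For $\nu$-a.e.\ $y$ there are a Carnot subgroup $\H_y$ of Hausdorff dimension $Q$ and a number $c(y)\in(0,\infty)$ such that
$$\nu_{y,r}\to c(y)\,\HH^Q|_{\H_y}\quad\text{weakly as } r\to0.$$
\end{theorem}

Thus the image has a density almost everywhere, and it is $\mathcal{P}_Q$-rectifiable in the sense of Antonelli and Merlo \cite{AnM}. Theorem \ref{imagethm} follows in turn from a statement that involves neither a map nor a Poincar\'e inequality. Its terminology is explained in Section \ref{backsec}.

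\begin{theorem}\label{measurethm}
Let $m$ be a finite Borel measure on a Carnot group $\G$, and let $Q>0$. Let $a_1,\dots,a_k$ be horizontal fields with measure divergence with respect to $m$, and let $\H_y$ be the Carnot subgroup generated by $a_1(y),\dots,a_k(y)$. Let $S$ be the set of points $y$ at which
$$0<\liminf_{r\to0}\frac{m(B(y,r))}{r^Q}\le\limsup_{r\to0}\frac{m(B(y,r))}{r^Q}<\infty\quad\text{and}\quad\Hdim(\H_y)\ge Q.$$
Then for $m$-a.e.\ $y\in S$ we have $\Hdim(\H_y)=Q$, and $m_{y,r}$ converges weakly, as $r\to0$, to a positive multiple of $\HH^Q|_{\H_y}$.
\end{theorem}

The closest earlier results concern measures with enough Alberti representations. Bate and Li \cite{BL} treated Euclidean charts. The case of full dimension, $\H_y=\G$, was treated by De Philippis, Marchese, Merlo, Pinamonti, and Rindler \cite{DMMPR} and by Antonelli, Le Donne, and Merlo \cite{ALM}. In a Euclidean space one can pass to full dimension by projecting onto $\H_y$. As pointed out in \cite{DK}, a Carnot group need not admit a Lipschitz projection onto a Carnot subgroup, and this is the main difficulty.

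\subsection{Outline of the proof}
A blowup of $m$ is a finite weighted sum of parallel cosets of $\H_y$, as in \cite[Section 6]{DK}. We must rule out that the density rises slowly over many scales and then drops as one coset splits into several. We begin at a scale where the density is nearly minimal, and we stop when it has risen by a fixed factor smaller than $2$. Until then $m$ stays close to a single coset, and we approximate it at each scale by a smooth surface. By Stokes' theorem, the volume of these surfaces changes from scale to scale by an error that is \emph{quadratic} in their deviation from flatness. A Carleson estimate makes the sum of these errors small. So both mass and volume are conserved, and the density cannot have risen.

Several ingredients have precedents. The use of approximating surfaces with square-summable errors follows the Reifenberg constructions of David and Toro \cite{DT}, and our Carleson estimate is in the spirit of Dorronsoro's theorem \cite{Do}. Antonelli and Young \cite{AY} used estimates of that type to control the measure of vertical curves in Heisenberg groups. The passage from curves to vector fields is a variant of constructions in \cite{AlM,DMMPR}.

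Section \ref{backsec} contains background. Section \ref{tansec} describes the blowups and sets up the stopping time, and Section \ref{localsec} proves the estimates at a single scale. The proof of Theorem \ref{measurethm} is completed in Section \ref{volumesec}. Theorems \ref{piecethm} and \ref{imagethm} are proved in Section \ref{piecesec}.

\section{Background}\label{backsec}

\subsection{Carnot groups}
We identify a Carnot group $\G$ with its Lie algebra $V_1\oplus\dots\oplus V_p$ by the exponential map. The identity is then $0$, and $z^{-1}=-z$. We fix a Euclidean norm $|\cdot|$ for which the layers are orthogonal. We write $\pi$ for the projection onto $V_1$, $\delta_r$ for the dilations, and $d$ for the Carnot--Carath\'eodory metric. Balls are open $d$-balls, and $B_R=B(0,R)$. For $e$ in the Lie algebra, the associated left-invariant derivative is
$$\nabla_e\varphi(z)=\frac{d}{dt}\Big|_{t=0}\varphi(z\cdot te).$$

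A linear subspace is \emph{graded} if it is invariant under dilations. If $\h$ and $W$ are complementary graded subspaces, then every $z\in\G$ factors uniquely as
\begin{equation}\label{factor}
z=w(z)\,h(z),\qquad w(z)\in W,\quad h(z)\in\h .
\end{equation}
Indeed, one can solve for the layers of $w(z)$ and $h(z)$ in increasing order. The maps $w$ and $h$ are polynomial, commute with dilations, and depend continuously on $\h$.

The \emph{Carnot subgroup} $\H$ generated by a subset of $V_1$ is the Lie subalgebra that it generates, viewed as a subgroup. It is graded, and its Hausdorff dimension is $\Hdim(\H)=\sum_l l\dim(\H\cap V_l)$. Lebesgue measure on $\H$ and Hausdorff measure of this dimension are both Haar measures.

\begin{definition}
A \emph{horizontal field} is a bounded Borel map $a\colon\G\to V_1$. It has \emph{measure divergence} with respect to $m$ if there is a finite Borel measure $\sigma$ such that
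\begin{equation}\label{div}
\Big|\int\nabla_{a(z)}\varphi(z)\,dm(z)\Big|\le\int|\varphi|\,d\sigma\qquad\text{for all }\varphi\in C_c^\infty(\G).
\end{equation}
\end{definition}

\subsection{Densities and cubes}\label{densitysec}
We use the following standard facts \cite[2.10.19]{Fe}. A finite Borel measure $\sigma$ has finite upper $Q$-density at $\HH^Q$-a.e.\ point. If $F$ is Borel and $\sigma(F)=0$, then $\sigma(B(y,r))=o(r^Q)$ at $\HH^Q$-a.e.\ $y\in F$. Moreover, a finite measure $m$ is absolutely continuous with respect to $\HH^Q$ on the set where its upper $Q$-density is finite. Together with Lusin's theorem, these facts show that for bounded Borel $g$ and $m$-a.e.\ $y$ in that set,
\begin{equation}\label{lebesgue}
\int_{B(y,r)}|g-g(y)|\,dm=o(r^Q).
\end{equation}

We also use the adjacent dyadic systems of Hyt\"onen and Kairema \cite[Theorem 4.1]{HK}. There are $q\in(0,1)$, $C<\infty$, and finitely many systems $(\mathcal D_l)_{l\in\mathbb Z}$ of nested countable Borel partitions of $\G$ with the following properties. The cubes in $\mathcal D_l$ have diameter at most $Cq^l$. Every ball of radius $r$ lies in a cube of some generation $l$ with $q^l\le Cr$, in one of the systems.

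\subsection{Maps from PI spaces}\label{PIsec}
Let $X$ be an Ahlfors $Q$-regular PI space, $A\subset X$ a compact set, and $f\colon A\to\G$ a Lipschitz map with $\HH^Q(f(A))>0$. By Cheeger's theorem \cite{Ch}, $(A,\HH^Q)$ is a Lipschitz differentiability space; see \cite[Proposition 2.10]{DK}. In each chart $(U,\phi\colon A\to\R^N)$, at almost every $x\in U$, there is a unique linear map $Df_x\colon\R^N\to V_1$ with
$$\pi f(x')-\pi f(x)=Df_x(\phi(x')-\phi(x))+o(d(x,x')).$$
Let $V(x)$ be its image. We need three results from \cite{DK}, cited with the numbering of the arXiv version.

\begin{theorem}[\cite{DK}, Lemma 6.1 and Theorems 4.2 and 1.4]\label{DKthm}
Let $\nu=\HH^Q|_{f(A)}$.
\begin{enumerate}[\normalfont(i)]
\item The measure $\nu$ has positive lower $Q$-density at $\nu$-a.e.\ point.
\item Outside a subset of $A$ whose image is $\nu$-null, $V(x)$ generates a Carnot subgroup of Hausdorff dimension $Q$.
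\item Suppose that at $\nu$-a.e.\ point every tangent measure of $\nu$ has connected support. Then there are countably many compact sets $A_i\subset A$ on which $f$ is bi-Lipschitz, with $\nu(f(A\setminus\bigcup_iA_i))=0$.
\end{enumerate}
\end{theorem}

A \emph{fragment} in $A$ is a bi-Lipschitz map from a compact subset of $\R$ into $A$. The space $\Gamma$ of fragments carries the Hausdorff metric on graphs. Bate proved that a chart of dimension $N$ splits into countably many pieces with $N$ independent Alberti representations. We use his result in the following form.

\begin{theorem}[\cite{Ba}, Theorem 6.6]\label{batethm}
Up to a null set, $A$ is a countable union of charts $(U,\phi\colon A\to\R^N)$ with the following property. There are Borel probability measures $\mathbb P_1,\dots,\mathbb P_N$ on $\Gamma$ and closed cones $K_1,\dots,K_N\subset\R^N$ such that
\begin{enumerate}[\normalfont(i)]
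\item any nonzero vectors $v_1\in K_1,\dots,v_N\in K_N$ are linearly independent;
\item for each $i$ and each Borel set $Y\subset U$ of positive measure, the set of $(\gamma,t)$ with $\gamma(t)\in Y$ and $(\phi\circ\gamma)'(t)\in K_i\setminus\{0\}$ has positive $\mathbb P_i\times dt$ measure.
\end{enumerate}
\end{theorem}

\section{Tangent measures and stopping scales}\label{tansec}

In Sections \ref{tansec}--\ref{volumesec}, the objects $m$, $a=(a_1,\dots,a_k)$, and $S$ are those of Theorem \ref{measurethm}. We fix one measure $\sigma$ for which \eqref{div} holds for every $a_i$. Choose an even function $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$ and $\psi=1$ on $B_{1/2}$, and set
$$\theta(y,r)=\int\psi\,dm_{y,r},\qquad\theta_*(y)=\liminf_{r\to0}\theta(y,r),\qquad\theta^*(y)=\limsup_{r\to0}\theta(y,r).$$
On $S$ we have $0<\theta_*\le\theta^*<\infty$.

\subsection{The structure of blowups}
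Call a compact set $F\subset S$ \emph{uniform} if
\begin{enumerate}[(U1)]
\item $a$ and $\theta_*$ are continuous on $F$;
\item $\inf_{0<r<t}\theta(y,r)\to\theta_*(y)$ uniformly on $F$ as $t\to0$;
\item for some $C_0$, we have $(m+\sigma)(B(y,r))\le C_0r^Q$ for all $y\in F$ and $r>0$.
\end{enumerate}
By subsection \ref{densitysec} and the theorems of Lusin and Egorov, every Borel subset of $S$ of positive measure contains a uniform set of positive measure. Almost every $y\in F$ is a \emph{density point} of $F$, meaning that $m(B(y,r)\setminus F)=o(r^Q)$.

Given a uniform set $F$ and a point $y_0\in F$, we write $\H=\H_{y_0}$, $W=\H^\perp$, $a^0=a(y_0)$, and $\theta_0=\theta_*(y_0)$. Let $\lambda$ be the Haar measure on $\H$ with $\int\psi\,d\lambda=1$, and let $\lambda_g$ be its left translate by $g\in\G$.

\begin{lemma}\label{blowup}
Let $y_j\in F$ converge to $y_0$, and let $r_j\to0$. Suppose that $m(B(y_j,Rr_j)\setminus F)=o(r_j^Q)$ for every $R$. Then $\Hdim(\H)=Q$ and, along a subsequence,
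$$m_{y_j,r_j}\to\hat m=c_1\lambda_{w_1}+\dots+c_L\lambda_{w_L},$$
where $w_1=0,w_2,\dots,w_L$ are distinct points of $W$ and each $c_l\ge\theta_0$. The sets $T_{y_j,r_j}(F)$ converge to $\supp\hat m$ in the local Hausdorff sense. Finally, the function $\hat\theta(z,r)=\int\psi\,d\hat m_{z,r}$ satisfies $\hat\theta(0,r)\to c_1+\dots+c_L$ as $r\to\infty$.
\end{lemma}

\begin{proof}
By (U3), we may assume that the measures converge to some $\hat m$ with $\hat m(B_R)\le C_0R^Q$ for all $R$. We may also assume that the sets converge to a closed set $\hat F\ni0$. The hypothesis gives $\supp\hat m\subset\hat F$. By (U1) and (U2),
\begin{equation}\label{lower}
\hat\theta(z,r)\ge\theta_0\qquad\text{for all } z\in\hat F\text{ and } r>0.
\end{equation}
Hence $\hat F=\supp\hat m$.

Let $\varphi\in C_c^\infty(B_R)$. Rescaling \eqref{div} and using (U3) gives
$$\Big|\int\nabla_{a_i(y_j\delta_{r_j}z)}\varphi(z)\,dm_{y_j,r_j}(z)\Big|\le C_0R^Qr_j\|\varphi\|_\infty.$$
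By (U1) and the hypothesis, it follows that $\int\nabla_{a_i^0}\varphi\,d\hat m=0$. So $\hat m$ is invariant under right multiplication by $ta_i^0$ for all $t$ and $i$, and hence by $\H$. In the coordinates \eqref{factor}, this says that $\hat m=\int_W\lambda_w\,d\varrho(w)$ for a nonzero Radon measure $\varrho$. With $Q'=\Hdim(\H)\ge Q$, we get
$$\hat\theta(z,r)=r^{Q'-Q}\int_W\int_\H\psi\big(\delta_{1/r}(z^{-1}w)h\big)\,d\lambda(h)\,d\varrho(w).$$
The inner integral is at most $\lambda(B_2)$. It tends to $1$ as $r\to\infty$. As $r\to0$, it tends to $1$ if $z\in w\H$ and to $0$ otherwise.

Since $\hat\theta(0,r)\le C_0$, Fatou's lemma shows that $Q'=Q$ and that $\varrho$ is finite. Dominated convergence then gives $\hat\theta(0,r)\to\varrho(W)$ as $r\to\infty$, and $\hat\theta(w,r)\to\varrho(\{w\})$ as $r\to0$. By \eqref{lower}, every point of $\supp\varrho$ is an atom of mass at least $\theta_0$.
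\end{proof}

Our main task is to prove the following.

\begin{prop}\label{densityprop}
We have $\theta^*=\theta_*$ at $m$-a.e.\ point of $S$.
\end{prop}

\begin{proof}[\textbf{Proof of Theorem \ref{measurethm}, given Proposition \ref{densityprop}}]
Almost every $y_0\in S$ is a density point of a uniform set and has $\theta^*(y_0)=\theta_0$. Apply Lemma \ref{blowup} with $y_j=y_0$ and any $r_j\to0$. The limit has $\hat\theta(0,r)=\theta_0$ for all $r$, so $\sum_l c_l=\theta_0$. Thus $L=1$ and $\hat m=\theta_0\lambda$.
\end{proof}

\subsection{Stopping scales}
From now until the end of Section \ref{volumesec}, we suppose that Proposition \ref{densityprop} is false. Then there are a number $\Theta$ and a uniform set $F$ of positive measure such that
\begin{equation}\label{threshold}
\theta_*(y)<\Theta<\min\{2\theta_*(y),\theta^*(y)\}\qquad\text{for every } y\in F.
\end{equation}
Fix a density point $y_0$ of $F$. After a left translation, we may assume that $y_0=0$.

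There are scales $t_j\to0$ with $m_{0,t_j}\to\theta_0\lambda$. To see this, apply Lemma \ref{blowup} at $0$, along scales on which $\theta(0,\cdot)\to\theta_0$. Then $\theta_0=\hat\theta(0,1)\ge c_1\ge\theta_0$. Hence $\hat m_{0,r}\to\theta_0\lambda$ as $r\to0$, and a diagonal argument produces the $t_j$.

We now rescale and suppress the index $j$. That is, $m$, $F$, $a$, and $\sigma$ will stand for
$$m_{0,t_j},\qquad\delta_{1/t_j}F,\qquad a\circ\delta_{t_j},\qquad t_j\sigma_{0,t_j},$$
and $\theta$ is defined by the rescaled measure. Inequality \eqref{div} still holds. \emph{Constants $C$ and $O(\cdot)$ are independent of $j$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $j\to\infty$, uniformly in the points and scales involved. We always take $j$ large.}

Put $\e=t_j+m(B_3\setminus F)^{1/2}=o(1)$. For $y\in F$ and $r>0$, we have
\begin{equation}\label{upper}
m(B(y,r))\le C_0r^Q,\qquad\sigma(B(y,r))\le C_0\e r^Q.
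\end{equation}
On bounded sets, $m\to\theta_0\lambda$ and $F\to\H$, the mass outside $F$ is $o(1)$, and $a=a^0+o(1)$ on $F$. In particular, with $F_2=F\cap\overline{B}_2$ and any fixed $r_0>0$,
\begin{equation}\label{top}
\theta(y,r)=\theta_0+o(1)\qquad\text{for } y\in F_2\text{ and } r_0\le r\le1/r_0.
\end{equation}

For $y\in F_2$, let $\rho(y)$ be the largest $r\in(0,1]$ for which at least one of the following holds:
\begin{enumerate}[(a)]
\item $\theta(y,r)\ge\Theta$;
\item $m(B(y,r)\setminus F)\ge\e r^Q$.
\end{enumerate}
Such radii exist by \eqref{threshold}, and the set of them is closed under increasing limits. By \eqref{top} and the choice of $\e$, we have $\sup\rho=o(1)$. The open sets $\{y:\theta(y,r)>\Theta\}$, for $0<r\le1$, cover the compact set $F_2$. Hence $\inf\rho>0$ for each $j$. Define the positive $1$-Lipschitz function
$$s(z)=\inf_{y\in F_2}\big(\rho(y)+d(z,y)\big).$$
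Call a pair $(z,r)$ \emph{$M$-active} if $0<r\le1$ and $s(z)\le Mr$. Such a pair has $d(z,F)\le Mr$ and $z\in\overline{B}_{M+2}$.

\begin{lemma}\label{flat}
Fix $M,R\ge1$. Let $(z,r)$ be $M$-active, let $y$ be a point of $F$ nearest to $z$, and put $g=T_{z,r}(y)$.
\begin{enumerate}[\normalfont(i)]
\item There is $c\in[\theta_0,\Theta]$ such that $\int\varphi\,dm_{z,r}=c\int\varphi\,d\lambda_g+o(1)$, uniformly over $1$-Lipschitz functions $\varphi$ supported in $B_R$.
\item Within $B_R$, each of the sets $T_{z,r}(F)$ and $g\H$ is within distance $o(1)$ of the other.
\item $m(B(z,Rr)\setminus F)=o(1)r^Q$, and hence $\int_{B(z,Rr)}|a-a^0|^2\,dm=o(1)r^Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $z\in F_2$ and $\rho(z)\le r\le1$. It suffices to show that any sequence of such pairs, with $j\to\infty$, has a subsequence along which the conclusions hold. Fix $R'>1$. If $R'r\le1$, then both (a) and (b) fail at the radius $R'r$. If $R'r>1$, then \eqref{top} applies at that radius, and $m(B(z,R'r)\setminus F)=o(1)=o(1)r^Q$. So Lemma \ref{blowup} applies to the corresponding sequence before rescaling. The limit has $\hat\theta(0,R')\le\Theta$ for all $R'>1$. Therefore $\sum_l c_l\le\Theta<2\theta_0$, and $L=1$.

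In general, choose $y'\in F_2$ with $\rho(y')+d(z,y')\le(M+1)r$, and put $r'=\min\{1,(M+1)r\}$. The first case applies to $(y',r')$. The maps $T_{z,r}$ and $T_{y',r'}$ differ by a translation and a dilation from a fixed compact family. The conclusions follow, since by the convergence of the sets the limiting coset contains the limit of $g$.
\end{proof}

In particular, if $y\in F$ and $(y,r)$ is $M$-active, then $c=\theta(y,r)+o(1)$ and
\begin{equation}\label{lowermass}
m(B(y,r))\ge\theta_0r^Q/2.
\end{equation}

\section{Estimates at a single scale}\label{localsec}

\subsection{The transverse moment}
Let $P$ be the orthogonal projection onto $W$. Define $\Psi(z)=\psi(z)Pz$, which is odd, and set
$$\Phi(z,r)=\int\Psi\,dm_{z,r}\in W.$$
This is a smooth function on $\G\times(0,\infty)$. Near $F$, the zero set of $\Phi(\cdot,r)$ will be our approximating surface at scale $r$. (The case $W=\{0\}$ is allowed.)

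Let $n$ be the linear dimension of $\H$. Choose $n$ iterated brackets whose values at $a^0$ form a basis of $\H$. For $\bar a\in V_1^k$ near $a^0$, let $\h=\h(\bar a)$ be the span of their values at $\bar a$. This is a graded complement of $W$, and it tends to $\H$ as $\bar a\to a^0$. It need not be a subalgebra. Give $\h$ the Lebesgue measure $dh$ that projects along $W$ to $\lambda$, and define
$$\A\varphi(z)=\int_\h\varphi(zh)\,dh.$$
We write $w(z)$ and $h(z)$ for the factors \eqref{factor} determined by $W$ and $\h$. When $\bar a=a^0$, we write $w^0(z)$ for $w(z)$; this function is constant on the cosets $z\H$.

Since $\Psi$ is odd, $\A\Psi(0)=0$. Take $\bar a=a^0$ and $e\in W$. Because $P$ vanishes on $\H$,
$$\nabla_e\A\Psi(0)=\int\psi(h)\,P\frac{d}{dt}\Big|_{0}(te\cdot h)\,d\lambda(h),\qquad
\int\nabla_e\Psi\,d\lambda=\int\psi(h)\,P\frac{d}{dt}\Big|_{0}(h\cdot te)\,d\lambda(h).$$
If $e$ lies in a single layer, then each expression equals $e$ plus terms in higher layers. So both are invertible linear functions of $e\in W$. By continuity, we can fix an open neighborhood $\mathcal O$ of $0$ in $W$ and constants $C_1\ge1$ and $0<\kappa<1/4$ such that $w^0(\overline{B}_{2\kappa})\subset\mathcal O$ and, for all $\bar a$ near $a^0$,
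\begin{gather}
C_1^{-1}|w|\le|\A\Psi(w)|\le C_1|w|\qquad(w\in\mathcal O),\label{bilip}\\
\Big|\int\nabla_e\Psi\,d\lambda_g\Big|\ge C_1^{-1}|e|\qquad(e\in W,\ g\in B_{2\kappa}).\label{nondeg}
\end{gather}
Set $\tau=1/(2C_1^2)$. Let $\NN$ be the set of $4$-active pairs $(z,r)$ with $d(z,F)\le\kappa r$. Define
$$b(z,r)=\begin{cases}|\Phi(z,r)|&\text{if } d(z,F)\le\kappa r,\\ 1&\text{otherwise.}\end{cases}$$
By \eqref{upper}, $b\le C$.

\subsection{Approximate invariance}
Fix a radius $R\ge2$ that is large enough for the proof of Proposition \ref{local} below; it depends only on $\G$ and $\H$. Then fix $M\ge R$ so that every ball $B(z,Rr)$ lies in a dyadic cube $D\subset B(z,Mr)$, of a generation $l$ with $q^l\le Mr$.

In each dyadic system, let $E_l$ be the conditional expectation onto $\mathcal D_l$ with respect to $m$, and let $\Delta_l=E_{l+1}-E_l$. Put $a'=(a-a^0)\mathbf 1_{B_{M+6}}$, so that $\|a'\|_{L^2(m)}=o(1)$. Define
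$$u(z,r)=\e r+\sum_{\text{systems}}\ \sum_{l:\,q^l\le Mr}\frac{q^l}{r}\,|\Delta_la'(z)|^2,$$
and define $\alpha,\beta\ge0$ by
$$\alpha(z,r)^2=r^{-Q}\int_{B(z,Mr)}u(\cdot,r)\,dm,\qquad\beta(z,r)^2=r^{-Q}\int_{B(z,Mr)}b(\cdot,r)^2\,dm.$$
Integrating first in $r$, and then using the orthogonality of martingale differences, gives
\begin{equation}\label{ucarleson}
\int_0^1\int_{B_{M+6}}u(z,r)\,dm(z)\frac{dr}{r}\le C\e+C\|a'\|_{L^2(m)}^2=o(1).
\end{equation}

\begin{lemma}\label{invariance}
Let $(z,r)\in\NN$. Then $\alpha(z,r)$ and $\beta(z,r)$ are $o(1)$. Moreover, there is $\bar a=a^0+o(1)$ in $V_1^k$ such that, for all $i$ and all $\varphi\in C_c^\infty(B_R)$,
$$\Big|\int\nabla_{\bar a_i}\varphi\,dm_{z,r}\Big|\le C\alpha(z,r)\|\varphi\|_{C^2}.$$
\end{lemma}

\begin{proof}
Consider the cubes that meet $B(z,Mr)$ and belong to the coarsest generation occurring in $u$. Orthogonality on these cubes gives
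$$\alpha^2\le C\e+Cr^{-Q}\int_{B(z,Cr)}|a'|^2\,dm,$$
which is $o(1)$ by Lemma \ref{flat}(iii). Since $\int\Psi\,d\lambda=0$, Lemma \ref{flat}(i) gives $b(\cdot,r)=o(1)$ on $F\cap B(z,Mr)$. Hence $\beta=o(1)$, again by Lemma \ref{flat}(iii).

Choose $D\in\mathcal D_{l_0}$ with $B(z,Rr)\subset D\subset B(z,Mr)$ and $q^{l_0}\le Mr$. By \eqref{upper} and \eqref{lowermass}, $m(D)$ is comparable to $r^Q$. Let $\bar a$ be the $m$-average of $a$ on $D$. Then $\bar a=a^0+o(1)$.

Suppose that $\|\varphi\|_{C^2}\le1$. Let $G\colon\G\to V_1$ be the horizontal gradient of $\varphi$ composed with $T_{z,r}$. It is $C/r$-Lipschitz and supported in $D$. We must bound $r^{-Q}\int\langle G,\bar a_i\rangle\,dm$. By \eqref{div}, \eqref{upper}, and the term $\e r$ in $u$,
$$r^{-Q}\Big|\int\langle G,a_i\rangle\,dm\Big|\le C\e r\le C\alpha.$$
Next, $E_lG\to G$ in $L^\infty(m)$, and $|\Delta_lG|\le Cq^l/r$. Therefore
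$$\Big|\int_D\langle G,a_i-\bar a_i\rangle\,dm\Big|=\Big|\sum_{l\ge l_0}\int_D\langle\Delta_lG,\Delta_la_i'\rangle\,dm\Big|\le C\int_D\sum_{l\ge l_0}\frac{q^l}{r}|\Delta_la'|\,dm.$$
By the Cauchy--Schwarz inequality, this is at most $Cm(D)^{1/2}(\int_Du\,dm)^{1/2}\le Cr^Q\alpha$.
\end{proof}

\subsection{Linearization}
Put $\E=\alpha+\beta^2$. It will be essential that $\beta$ appears squared.

\begin{prop}\label{local}
Let $(z,r)\in\NN$. Write $\E=\E(z,r)$ and $\h=\h(\bar a)$, with $\bar a$ as in Lemma \ref{invariance}.
\begin{enumerate}[\normalfont(i)]
\item If $d(z,F)\le\kappa\tau r$, then $b(z,r)\le\frac12b(z,\tau r)+C\E$.
\item If $\Phi(z,r)=0$, then $d(z,F)=o(1)r$. Moreover, at the point $(0,1)$, the function $\tilde\Phi(x,t)=\Phi(z\delta_r(x),rt)$ satisfies
$$|\partial_t\tilde\Phi|\le C\E,\qquad|\nabla_e\tilde\Phi|\le C\E|e|\ \ (e\in\h),\qquad|\nabla_e\tilde\Phi|\ge C^{-1}|e|\ \ (e\in W).$$
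\end{enumerate}
\end{prop}

\begin{proof}
Applying $T_{z,r}$, we may assume that $(z,r)=(0,1)$, and we use the letter $z$ for other points. By Lemma \ref{flat}, $m$ is close to $c\lambda_g$ and $F$ is close to $g\H$, where $d(0,g)\le\kappa$. In this proof, all points range over fixed bounded sets, and all test functions range over fixed bounded subsets of $C_c^\infty$. Errors are measured in the Euclidean norm.

\smallskip
\emph{Step 1: $\h$ is almost a subalgebra.}
If $e$ is an iterated bracket of the $\bar a_i$, then $\nabla_e$ is the corresponding commutator. So $\nabla_e\varphi$ is a sum of terms $\nabla_{\bar a_i}\varphi'$, where $\varphi'$ is a derivative of $\varphi$. Lemma \ref{invariance} gives
\begin{equation}\label{inv}
\int\nabla_e\varphi\,dm=O(\alpha)\qquad\text{for test functions }\varphi\text{ supported in } B_R.
\end{equation}
By linearity, \eqref{inv} holds for $e\in\h$, and for $e=[e',e'']$ with $e',e''\in\h$. Write $[e',e'']=e_1+e_2$ with $e_1\in\h$ and $e_2\in W$. Subtracting, we get $\int\nabla_{e_2}\Psi\,dm=O(\alpha)$. By \eqref{nondeg} and Lemma \ref{flat}, the left side has norm at least $|e_2|/C$. Bilinearity now gives $|e_2|\le C\alpha|e'||e''|$.

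For $h_0,h\in\h$, define $h_0*h\in\h$ by the Baker--Campbell--Hausdorff formula, with every bracket followed by the projection onto $\h$ along $W$. Every nonzero bracket in that formula contains $h_0$. Hence
\begin{equation}\label{star}
h_0h=h_0*h+O(\alpha|h_0|).
\end{equation}
Each layer of $h_0*h-h$ depends only on $h_0$ and on lower layers of $h$. So $h\mapsto h_0*h$ is a bijection of $\h$ that preserves $dh$, and its inverse is locally bounded uniformly in $h_0$. Changing variables, we obtain
\begin{equation}\label{Ainv}
\A\varphi(zh_0)=\A\varphi(z)+O(\alpha|h_0|)\qquad(h_0\in\h).
\end{equation}

\smallskip
\emph{Step 2: replacing $m$ by a single sheet.}
There is a constant $R_0$ such that every $w\in W$ with $d(w,g\H)\le2$ lies in $B_{R_0}$, whatever the point $g\in B_1$. Otherwise, dilating and passing to a limit would give a nonzero point of $W\cap\H$.

Put $\xi(z)=\xi_1(w(z))\xi_2(h(z))$, where $\xi_1$ and $\xi_2$ are nonnegative test functions chosen as follows. The function $\xi_1$ equals $1$ on $w(B_{R_0+2})$. The function $\xi_2$ is supported in $B_1$, and $\int_\h\xi_2\,dh=1$. Then $\A\xi=\xi_1$ on $W$, so \eqref{Ainv} gives $\A\xi=1+O(\alpha)$ on $B_{R_0+2}$.

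Let $\varphi$ be a test function supported in $B_{R_0+2}$, and let $h\in\h$. The function
$$z\mapsto\varphi\big(z\cdot(-th)\big)\,\xi\big(z\cdot(1-t)h\big),\qquad0\le t\le1,$$
has $t$-derivative equal to $-\nabla_h$ of itself. So \eqref{inv} yields
$$\int\varphi(z)\xi(zh)\,dm(z)=\int\varphi(zh^{-1})\xi(z)\,dm(z)+O(\alpha).$$
Both integrals vanish unless $h$ lies in a fixed bounded set. We take $R$ so large that $B_R$ contains $\supp\xi$ and the supports of all these functions. Integrating in $h$ and using \eqref{Ainv}, we find that
$$\int\varphi\,dm=\int\varphi\,\A\xi\,dm+O(\alpha)=\int\xi\,\A\varphi\,dm+O(\alpha)=\int\xi(z)\,\A\varphi(w(z))\,dm(z)+O(\alpha).$$
Define
$$c'=\int\xi\,dm,\qquad\bar w=\frac1{c'}\int w(z)\xi(z)\,dm(z),\qquad\V=\int|w(z)-\bar w|^2\xi(z)\,dm(z).$$
By Lemma \ref{flat}, $c'=c+o(1)$, $\bar w=w^0(g)+o(1)$, and $\V=o(1)$. Expand $\A\varphi|_W$ to first order at $\bar w$. The linear term integrates to zero, so
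\begin{equation}\label{sheet}
\int\varphi\,dm=c'\A\varphi(\bar w)+O(\alpha+\V).
\end{equation}

\smallskip
\emph{Step 3: bounding $\V$.}
Let $z\in B_{R_0+1}$ and $t\in\{\tau,1\}$, and put $w_z=w(z^{-1}\bar w)$. Apply \eqref{sheet} to $t^{-Q}\Psi\circ T_{z,t}$. The dilation $\delta_t$ multiplies $dh$ by $t^Q$, so with \eqref{Ainv} we get
\begin{equation}\label{Phi}
\Phi(z,t)=c'\A\Psi(\delta_{1/t}w_z)+O(\alpha+\V).
\end{equation}
Suppose also that $d(z,F)\le\kappa t$. Then $z\in g\H x$ for some $x$ with $d(0,x)\le\kappa t+o(1)$. Hence $z^{-1}\bar w$ is within $o(1)$ of $x^{-1}\H$, and
\begin{equation}\label{inO}
\delta_{1/t}w_z=w^0(\delta_{1/t}x^{-1})+o(1)\in\mathcal O.
\end{equation}

Now let $z\in\supp\xi$, and suppose that $d(z,F)\le\kappa$. Then $d(w(z),g\H)\le2$, so $z\in B_{R_0+1}$. By \eqref{Phi}, \eqref{inO}, and \eqref{bilip}, we have $|w_z|\le C(b(z,1)+\alpha+\V)$. With $h_1=h(z^{-1}\bar w)$, equation \eqref{star} gives
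$$\bar w=w(z)\,h(z)\,w_z\,h_1=w(z)\,\big(h(z)*h_1\big)+O(|w_z|+\alpha).$$
Applying the polynomial map $w(\cdot)$ to both sides, we conclude that
$$|w(z)-\bar w|\le C\big(b(z,1)+\alpha+\V\big).$$
This bound also holds at the remaining points of $\supp\xi$, where $b(z,1)=1$. Thus $\V\le C\beta^2+C(\alpha+\V)^2$. Since $\alpha$ and $\V$ are $o(1)$, it follows that $\V\le C\E$.

\smallskip
\emph{Step 4: conclusion.}
At $z=0$ we have $w_z=\bar w$. If $d(0,F)\le\kappa\tau$, then \eqref{Phi} and \eqref{inO} apply for both values of $t$. By \eqref{bilip},
$$b(0,1)\le c'C_1|\bar w|+C\E\le c'C_1\tau|\delta_{1/\tau}\bar w|+C\E\le C_1^2\tau\,b(0,\tau)+C\E.$$
This proves (i).

Suppose next that $\Phi(0,1)=0$. Then \eqref{Phi}, \eqref{inO}, and \eqref{bilip} give $|\bar w|\le C\E$. In particular $w^0(g)=o(1)$, so $d(0,F)=o(1)$. Moreover, \eqref{sheet} becomes
$$\int\varphi\,dm=c'\A\varphi(0)+O(\E).$$
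The derivative $\partial_t\Phi(0,1)$ is the $m$-integral of an odd test function, so it is $O(\E)$. For a unit vector $e$, take $\varphi(z)=\frac{d}{dt}|_{0}\Psi((-te)\cdot z)$. This gives
$$\nabla_e\Phi(0,1)=-c'\nabla_e\A\Psi(0)+O(\E).$$
If $e\in\h$, the right side is $O(\E)$ by \eqref{Ainv}. If $e\in W$, its norm is at least $1/C$ by \eqref{bilip}. This proves (ii).
\end{proof}

\section{Conservation of volume}\label{volumesec}

\subsection{A Carleson estimate}

\begin{lemma}\label{carleson}
Let $(\mu_r)_{0<r\le1}$ be a measurable family of measures, with $\mu_r$ concentrated on $\NN_r=\{z:(z,r)\in\NN\}$. Suppose that $\mu_r(B(z,Mr))\le Cr^Q$ for all $z$ and $r$. Then
$$\int_0^1\int\E(z,r)^2\,d\mu_r(z)\frac{dr}{r}=o(1).$$
\end{lemma}

\begin{proof}
Let $I$ be the integral of $b^2\,dm\,dr/r$ over all $(M+4)$-active pairs. It is finite, because $\inf s>0$. On $\NN$ we have $\E^2\le2\alpha^2+o(1)\beta^2$. So Fubini's theorem and \eqref{ucarleson} give
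\begin{equation}\label{fubini}
\int_0^1\int\E^2\,d\mu_r\frac{dr}{r}\le o(1)(1+I).
\end{equation}
It remains to show that $I\le C$.

The pairs with $s(z)/(M+4)\le r\le s(z)/(\kappa\tau)$ contribute at most $Cm(\overline{B}_{M+6})\le C$ to $I$. Suppose that $s(z)/(\kappa\tau)\le r\le1$. Then $(z,r)\in\NN$, the pair $(z,\tau r)$ is $(M+4)$-active, and Proposition \ref{local}(i) gives
$$b(z,r)^2\le\tfrac12b(z,\tau r)^2+C\E(z,r)^2.$$
Integrate this inequality, and apply \eqref{fubini} to the measures $m|_{\NN_r}$, as \eqref{upper} allows. The result is $I\le C+\frac12I+o(1)(1+I)$. Hence $I\le C$.
\end{proof}

\subsection{The approximating surfaces}
Define
$$\Sigma=\{(z,r)\in\G\times(0,1]:\ s(z)<4r,\ \ d(z,F)<\kappa r,\ \ \Phi(z,r)=0\},$$
and let $\Sigma_r=\{z:(z,r)\in\Sigma\}$. By Proposition \ref{local}(ii), $\Sigma$ is a smooth $(n+1)$-dimensional manifold with boundary $\Sigma_1\times\{1\}$, and each $\Sigma_r$ is a smooth $n$-dimensional submanifold of $\G$. The same proposition gives two further facts at each $(z,r)\in\Sigma$.
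\begin{itemize}
\item The tangent space of $T_{z,r}(\Sigma_r)$ at $0$ is the graph of a linear map $\h\to W$ of norm at most $C\E(z,r)$.
\item There is a unique $v=v(z,r)\in W$ such that $Z=r\partial_r+\nabla_{\delta_rv}$ is tangent to $\Sigma$. It satisfies $|v|\le C\E(z,r)$.
\end{itemize}

Let $\omega$ be the left-invariant $n$-form on $\G$ whose value at $0$ is the volume form of $\lambda$ composed with the orthogonal projection onto $\H$. Then $\delta_t^*\omega=t^Q\omega$, and the contraction of $\omega$ with $\nabla_e$ vanishes for every $e\in W$. The form $\omega$ is nowhere zero on $\Sigma_r$, so it defines an orientation and a positive measure $\omega_r$ there. We pull $\omega$ back to $\G\times(0,1]$ and orient $\Sigma$ by $dr\wedge\omega$.

The form $\omega$ need not be closed. The next lemma shows that this causes only a quadratic error.

\begin{lemma}\label{stokes}
If $\chi$ is smooth on $\G\times(0,1]$ and $\Sigma\cap\supp\chi$ is compact, then
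$$\int\chi(\cdot,1)\,d\omega_1=\int_0^1\int(Z\chi+J\chi)\,d\omega_r\frac{dr}{r},\qquad\text{where }|J|\le C\E^2.$$
\end{lemma}

\begin{proof}
The contraction of $\omega$ with $Z$ vanishes. So on $\Sigma$ we have
$$d(\chi\omega)=(Z\chi+J\chi)\frac{dr}{r}\wedge\omega,\qquad J=\frac{d\omega(Z,e_1,\dots,e_n)}{\omega(e_1,\dots,e_n)},$$
where $e_1,\dots,e_n$ is any basis of the tangent space of $\Sigma_r$. Stokes' theorem gives the identity.

Both $\omega$ and $d\omega$ are left-invariant and homogeneous of degree $Q$. We may therefore compute $J$ after applying $T_{z,r}$, which replaces $Z$ by $v$ in the formula. Let $\bar e_1,\dots,\bar e_n$ be an orthonormal basis of $\h$ with each vector in a single layer. Their degrees add up to $Q$. For $e\in V_l$, homogeneity gives
$$t^{Q+l}\,d\omega(e,\bar e_1,\dots,\bar e_n)=t^Q\,d\omega(e,\bar e_1,\dots,\bar e_n)\qquad\text{for all } t>0.$$
Hence $d\omega(v,\bar e_1,\dots,\bar e_n)=0$. We can choose $e_i=\bar e_i+O(\E)$, and then $|\omega(e_1,\dots,e_n)|\ge1/C$. So $|J|\le C|v|\E\le C\E^2$.
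\end{proof}

\begin{lemma}\label{surface}
Let $y\in F$ and $0<r\le1$.
\begin{enumerate}[\normalfont(i)]
\item Suppose that $s<4r$ on a ball $B(y,r')$ with $r'\le3r$. If $\varphi$ is $C/r$-Lipschitz and supported in this ball, then $\int\varphi\,d\omega_r=\int\varphi\,d\lambda_y+o(1)r^Q$.
\item For all $t\ge r$, we have $\omega_r(B(y,t))\le Ct^Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y'\in F$ with $(y',r)$ $5$-active, and apply $T_{y',r}$. By Lemma \ref{flat}, the function $\Phi(\cdot,1)$ is then $o(1)$-close, in $C^1$ on bounded sets, to
$$\Phi_0(z)=c\int\Psi(z^{-1}h)\,d\lambda(h).$$
For $h\in\H$ and $x\in B_{2\kappa}$, we have $\Phi_0(hx)=c\A\Psi(w^0(x^{-1}))$, where $\A$ is formed with $\bar a=a^0$. By \eqref{bilip}, the zero set of $\Phi_0$ in $\H B_{2\kappa}$ is exactly $\H$, and $\Phi_0$ is a submersion along $\H$. By the implicit function theorem and Lemma \ref{flat}(ii), the set $\{\Phi(\cdot,1)=0,\ d(\cdot,F)<\kappa\}$ is therefore, on bounded sets, a single graph over $\H$ that is $o(1)$-close to $\H$ in $C^1$. This proves (i), and it shows that $\omega_r(B(y',3r))\le Cr^Q$.

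For (ii), take a maximal $2r$-separated family of points $y'\in F$ that lie within $\kappa r$ of $\Sigma_r\cap B(y,t)$. Each pair $(y',r)$ is $5$-active, and the balls $B(y',3r)$ cover $\Sigma_r\cap B(y,t)$. The balls $B(y',r)$ are disjoint and lie in $B(y,3t)$. By \eqref{lowermass} and \eqref{upper}, there are at most $C(t/r)^Q$ of them.
\end{proof}

In particular, Lemma \ref{carleson} applies with $\mu_r=\omega_r$.

\subsection{Comparing mass and volume}

\begin{proof}[\textbf{Proof of Proposition \ref{densityprop}}]
By the basic covering lemma, there are disjoint balls $B(y_i,\rho_i)$, with $y_i\in F_2$ and $\rho_i=\rho(y_i)$, such that each $y\in F_2$ satisfies
\begin{equation}\label{vitali}
\rho(y)\le2\rho_i\quad\text{and}\quad d(y,y_i)\le3\rho_i\qquad\text{for some } i.
\end{equation}
The family is finite, because $\inf\rho>0$. By \eqref{lowermass}, $\sum_i\rho_i^Q\le C$. Call $i$ \emph{good} if $\theta(y_i,\rho_i)\ge\Theta$. The other indices satisfy the stopping condition (b), so
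\begin{equation}\label{bad}
\sum_{i\text{ not good}}\rho_i^Q\le\e^{-1}m(B_3\setminus F)\le\e.
\end{equation}

Fix $\zeta\in C_c^\infty(B_5)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_4$. Fix a smooth nonincreasing function $\eta$ that equals $1$ on $[0,2]$ and $0$ on $[3,\infty)$. Define
$$\chi(z,r)=\psi(z)\prod_i\Big(1-\zeta(T_{y_i,\rho_i}z)\,\eta(r/\rho_i)\Big).$$
Then $0\le\chi\le1$, the function $\chi$ is nondecreasing in $r$, and $\chi(\cdot,1)=\psi$.

We claim that $\Sigma\cap\supp\chi$ is compact. Let $(z,r)$ be a limit of points of this set. Then $z\in\overline{B}_1$, $r\ge\frac14\inf s>0$, and $\Phi(z,r)=0$. By Proposition \ref{local}(ii), there is $y\in F_2$ with $d(z,y)<\kappa r$. If $\rho(y)>r$, then \eqref{vitali} gives an index $i$ with $r<2\rho_i$ and $d(z,y_i)<4\rho_i$. In that case $\chi$ vanishes near $(z,r)$, which is impossible. So $\rho(y)\le r$ and $s(z)<4r$. Thus $(z,r)\in\Sigma$, which proves the claim.

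Now apply Lemma \ref{stokes}. The left side is $1+o(1)$ by Lemma \ref{surface}(i). The term containing $J$ is $o(1)$ by Lemma \ref{carleson}. It remains to treat the two parts of $Z\chi$.

For $|e|\le1$, differentiating the product gives
\begin{equation}\label{gradient}
|\nabla_{\delta_re}\chi(z,r)|\le Cr\mathbf 1_{B_1}(z)+C\sum_{i:\,r\le3\rho_i}\frac{r}{\rho_i}\mathbf 1_{B(y_i,5\rho_i)}(z).
\end{equation}
Since $|v|=o(1)$, Lemma \ref{surface}(ii) shows that
$$\int_0^1\int|\nabla_{\delta_rv}\chi|\,d\omega_r\frac{dr}{r}\le o(1)\Big(1+\sum_i\rho_i^Q\Big)=o(1).$$

Next write $r\partial_r\chi=\sum_i\chi_i$, where $\chi_i\ge0$ is the term in which the $i$th factor is differentiated. The function $\chi_i$ is bounded by $C$ and supported in $B(y_i,5\rho_i)\times[2\rho_i,3\rho_i]$. On this set, $s(z)\le6\rho_i<4r$. The balls $B(y_i,\rho_i)$ are disjoint, so any point lies in boundedly many of the balls $B(y_i,5\rho_i)$ with $\rho_i$ in a given dyadic range. The sum in \eqref{gradient} is therefore bounded by a convergent geometric series. The same computation shows that $\chi_i(\cdot,r)$ is $C/r$-Lipschitz.

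For $r\in[2\rho_i,3\rho_i]$, apply Lemma \ref{surface}(i), and then Lemma \ref{flat}(i) at $(y_i,\rho_i)$. This gives
$$\int\chi_i\,d\omega_r=\int\chi_i\,d\lambda_{y_i}+o(1)\rho_i^Q=\frac1{\theta(y_i,\rho_i)}\int\chi_i\,dm+o(1)\rho_i^Q.$$
For good $i$, the coefficient is at most $1/\Theta$. By \eqref{bad}, the other indices contribute $o(1)$ in total. Altogether,
$$1\le\frac1\Theta\int\!\!\int_0^1\partial_r\chi(z,r)\,dr\,dm(z)+o(1)\le\frac1\Theta\int\psi\,dm+o(1)=\frac{\theta_0}{\Theta}+o(1).$$
Since $\theta_0<\Theta$, this is a contradiction. This proves Proposition \ref{densityprop}, and with it Theorem \ref{measurethm}.
\end{proof}

\section{Bi-Lipschitz pieces for maps into Carnot groups}\label{piecesec}

We return to the setting of subsection \ref{PIsec}, with $\nu=\HH^Q|_{f(A)}$. To apply Theorem \ref{measurethm}, we turn the fragments of Theorem \ref{batethm} into horizontal fields.

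\begin{lemma}\label{fields}
There are a finite Borel measure $m\ge\nu$ on $\G$, and horizontal fields $a_1,a_2,\dots$ with measure divergence with respect to $m$, such that
$$V(x)\subset\operatorname{span}\{a_i(f(x)):i\ge1\}\qquad\text{for }\HH^Q\text{-a.e.\ }x\in A.$$
\end{lemma}

\begin{proof}
Let $\mathbb P$ be a convex combination, with positive coefficients, of the countably many measures on $\Gamma$ given by Theorem \ref{batethm}. After increasing affine changes of parameter, we may assume that all the fragments have domains in $[0,1]$.

Extend each $f\circ\gamma$ to a Lipschitz curve $\tilde\gamma\colon[0,1]\to\G$. To do this, fill the gaps of the domain with constant-speed geodesics, and keep the curve constant before the first point and after the last. We use a Borel choice of a geodesic between each pair of points of $\G$, so that $\Lambda(\gamma,t)=\tilde\gamma(t)$ is Borel. Put $\dot\Lambda(\gamma,t)=(\pi\circ\tilde\gamma)'(t)$, and define
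$$\mathbb Q=\mathbb P\times dt,\qquad m=\nu+\Lambda_\#\mathbb Q.$$

Let $\Gamma_L$ be the set of $L$-Lipschitz fragments. Consider the countable family of rectangles $\mathcal B=(\Gamma'\cap\Gamma_L)\times[t_1,t_2]$. Here $L\in\mathbb N$, the numbers $t_1\le t_2$ in $[0,1]$ are rational, and $\Gamma'$ belongs to a fixed countable algebra that generates the Borel sets of $\Gamma$. The function $\dot\Lambda$ is bounded on each $\mathcal B$. Hence there is a horizontal field $a_{\mathcal B}$ with
$$\Lambda_\#(\mathbf 1_{\mathcal B}\dot\Lambda\,\mathbb Q)=a_{\mathcal B}\,m.$$
Lipschitz curves in $\G$ are horizontal, so for $\varphi\in C_c^\infty(\G)$,
$$\int\nabla_{a_{\mathcal B}}\varphi\,dm=\int_{\Gamma'\cap\Gamma_L}\big(\varphi(\tilde\gamma(t_2))-\varphi(\tilde\gamma(t_1))\big)\,d\mathbb P(\gamma).$$
Thus $a_{\mathcal B}$ has measure divergence. Enumerate these fields as $a_1,a_2,\dots$.

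Let $\Pi(y)$ be the orthogonal projection of $V_1$ onto the orthogonal complement of $\operatorname{span}\{a_i(y):i\ge1\}$. It is a Borel function of $y$. For every rectangle $\mathcal B$,
$$\int_{\mathcal B}\Pi(\Lambda)\dot\Lambda\,d\mathbb Q=\int\Pi\,a_{\mathcal B}\,dm=0.$$
For each $L$, the rectangles form a generating $\pi$-system in $\Gamma_L\times[0,1]$. Hence $\Pi(\Lambda)\dot\Lambda=0$ holds $\mathbb Q$-almost everywhere.

Now fix a chart $(U,\phi)$ and cones $K_i$ as in Theorem \ref{batethm}. For $\mathbb Q$-a.e.\ $(\gamma,t)$ such that $x=\gamma(t)$ is a differentiability point in $U$, we have $\dot\Lambda(\gamma,t)=Df_x((\phi\circ\gamma)'(t))$. Let $Y_i$ be the Borel set of differentiability points $x\in U$ at which $\Pi(f(x))Df_x$ vanishes at no unit vector of $K_i$. By Theorem \ref{batethm}(ii), $Y_i$ is null. So for almost every $x\in U$, the map $\Pi(f(x))Df_x$ vanishes on a basis of $\R^N$. This proves the lemma.
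\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{imagethm}}]
We may assume that $\nu\ne0$. Take $m$ and the $a_i$ from Lemma \ref{fields}. By Theorem \ref{DKthm}(i) and subsection \ref{densitysec}, $m$ has positive lower and finite upper $Q$-density at $\nu$-a.e.\ point.

The map $f$ sends $\HH^Q$-null sets to $\nu$-null sets. So by Theorem \ref{DKthm}(ii) and Lemma \ref{fields}, for $\nu$-a.e.\ $y$ there is $k$ such that $a_1(y),\dots,a_k(y)$ generate a Carnot subgroup of Hausdorff dimension at least $Q$. Apply Theorem \ref{measurethm} for every $k$. We find that, for $\nu$-a.e.\ $y$, the measures $m_{y,r}$ converge to a positive multiple of $\HH^Q|_{\H_y}$, for some Carnot subgroup $\H_y$ of Hausdorff dimension $Q$.

Finally, write $\nu=gm$ with $0\le g\le1$. For $\nu$-a.e.\ $y$ we have $g(y)>0$, and \eqref{lebesgue} shows that $\nu_{y,r}-g(y)m_{y,r}\to0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{piecethm}}]
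Suppose first that $A$ is compact. We may assume that $\HH^Q(f(A))>0$. By Theorem \ref{imagethm}, at $\nu$-a.e.\ $y$ every tangent measure of $\nu$ is a multiple of $\HH^Q|_{\H_y}$, and so has connected support. Theorem \ref{DKthm}(iii) gives the decomposition.

For general $A$, extend $f$ to $\overline A$, which is possible because $\G$ is complete. Since $X$ is proper, $\overline A$ is a countable union of compact sets. Decompose each of them, and intersect the resulting pieces with $A$.

If $\HH^Q(f(A))>0$, then $\HH^Q(f(A_i))>0$ for some $i$. Since $f$ is Lipschitz, $\HH^Q(A_i)>0$. This is the conclusion of Conjecture \ref{conj}.
\end{proof}

\begin{remark}
Theorem \ref{piecethm} also sharpens the result on tangents in \cite[Theorem 1.3]{DK}, which provides one bi-Lipschitz tangent at each point outside a set with null image. Take $A$ compact. At a density point of a piece $A_i$, the tangents of $f$ and of $f|_{A_i}$ agree \cite[Lemma 3.10]{DK}. Hence, outside a set with null image, \emph{every} tangent of $f$ is bi-Lipschitz.
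\end{remark}

\end{document}
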